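\documentclass{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{dsfont}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathds{1}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}^d_+}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
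\newcommand{\oa}{\overline{a}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\epsilon}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Semimartingales with Memory and H\"older Volatility]{Continuous Semimartingales with Memory\\ and H\"older Volatility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{nonlinear semimartingales; path-dependent martingale problem; uniqueness in law; H\"older coefficients; stochastic delay equation; stochastic Volterra equation; stochastic heat equation}
\subjclass[2020]{60G65, 60G44, 60H10, 60H15, 60H20}

\begin{abstract}
We show that the law of a continuous semimartingale is determined by its local characteristics when the volatility is an elliptic and H\"older continuous function of finitely many linear functionals of the past. The H\"older exponent can be arbitrarily small, the functionals need no special structure, and the drift needs no continuity. For nonlinear continuous semimartingales with such a volatility and an uncertain path-dependent drift, we deduce that the set of models and the value function are continuous in time and path, without any Lipschitz condition. The uniqueness theorem also holds for infinite dimensional noise. It gives uniqueness in law, for nondegenerate H\"older noise coefficients of every order, for stochastic Volterra equations with arbitrary square integrable kernels and for the stochastic heat equation on an interval with multiplicative space-time white noise.
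\end{abstract}

\maketitle

\section{Introduction}

A \emph{nonlinear continuous semimartingale} is a family of sublinear expectations
\[
v(t,\omega) := \mathcal{E}_t(\psi)(\omega) := \sup_{P \in \cC(t,\omega)} E^P\big[\psi\big],
\]
where \(\cC(t,\omega)\) collects the laws that follow the path \(\omega\) until time \(t\) and then move as a semimartingale whose drift and volatility stay in a prescribed set \(\Theta(s,X)\). This framework is due to Criens and Niemann \cite{CN}. It builds on Peng's \(G\)-Brownian motion \cite{peng} and on the constructions in \cite{NN, NVH}.

Criens and Niemann prove that \(\cC\) is upper hemicontinuous under continuity, growth and convexity assumptions. To identify \(v\) as a continuous viscosity solution of a path-dependent Kolmogorov equation they also use lower hemicontinuity, which they obtain for locally Lipschitz coefficients. They show by example that continuity of the coefficients is not enough, and they relate the obstacle to martingale problems with irregular coefficients. Lipschitz conditions are also the basis of the path-dependent theory in \cite{CGRR, CF, TZ, zhou}.

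The obstacle is present even without uncertainty. If \(\Theta\) is single-valued, then \(\cC(t,\omega)\) is the solution set of a martingale problem, and continuity follows once this problem has only one solution. For diffusions, Stroock and Varadhan \cite{SV} showed that ellipticity can replace the Lipschitz condition. Their proof relies on estimates for finite dimensional partial differential equations. For path-dependent coefficients, the most general published substitute known to us is the theorem of Kulik and Scheutzow \cite{KS}. It covers elliptic volatilities that are H\"older continuous in the supremum norm with an exponent \emph{larger than} \(1/2\). Smaller exponents have been reached for particular functionals that extend the state to a finite dimensional Markov process, see \cite{BT, FL, menozzi}, and for certain completely monotone Volterra kernels, see \cite{hamaguchi}.

Our main result is uniqueness for volatilities of the form
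\begin{equation} \label{eq: intro a}
a(t,\omega) = \sa\big(t, \ell^1_t(\omega), \dots, \ell^m_t(\omega)\big),
\end{equation}
and for averages of such volatilities. Here \(\sa\) is elliptic and H\"older continuous with an \emph{arbitrary} positive exponent, and \(\ell^1_t, \dots, \ell^m_t\) are linear functionals of the path up to time \(t\). We need no Markovian lift, no H\"ormander condition and no smoothness of kernels. In particular, all discrete and distributed linear delays are covered. Let us describe the consequences.

First, we consider nonlinear semimartingales with volatility \eqref{eq: intro a} and an uncertain drift that depends continuously on the whole path. We prove that \(\cC\) is continuous, so that \(v\) is a continuous viscosity solution. We also show that \(\cC\) and \(v\) are stable under general continuous perturbations of \(\Theta\), which may include volatility uncertainty. For Markovian coefficients, the Feller property under drift uncertainty was studied in \cite{CNfeller}.

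Second, the proof works for singular kernels and for infinite dimensional noise. It gives uniqueness in law for continuous solutions of the stochastic Volterra equation
\[
Y_t = y(t) + \int_0^t K(t,s) \big( b(s,Y_s)\, ds + \sigma(s,Y_s)\, dW_s \big)
\]
with any square integrable kernel \(K\), and of the stochastic heat equation
\[
\partial_t u = \tfrac{1}{2} \partial_x^2 u + b(u) + \sigma(u) \dot{W}, \qquad x \in [0,1],
\]
whenever \(\sigma\) is nondegenerate and H\"older continuous of some order. For Volterra equations, the results in \cite{hamaguchi, MS} tie the regularity of \(\sigma\) to the singularity of the kernel. For the heat equation on the line, Mytnik and Perkins \cite{MP} proved pathwise uniqueness for exponents above \(3/4\), and Mueller, Mytnik and Perkins \cite{MMP} showed that uniqueness in law can fail below \(3/4\) when \(\sigma\) vanishes. Nondegenerate coefficients were treated by Han \cite{han} for exponents above \(3/4\), and by Bass and Perkins \cite{BP12} for a class of nonlocal smoothing coefficients. As far as we know, uniqueness in law for a general nondegenerate \(\sigma\) was open for every exponent below \(3/4\).

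We now explain the idea of the proof. As in \cite{SV}, see also \cite{BP09}, we localize until the volatility is close to a deterministic one, and we show that the distance between two solutions is at most half of itself. It\^o's formula replaces a test function by the product of its second derivative and the perturbation of the volatility. With memory, this product depends on \(m\) additional linear functionals, so the argument does not close in any fixed dimension. We therefore compare the two solutions on test functions of all dimensions at once. A test function is a bounded function of finitely many linear functionals, smoothed by a Gaussian kernel with covariance \(\Sigma\). If \(\Gamma\) is the covariance of these functionals under the Gaussian reference law, we give it the weight
\[
N = \frac{\det(\Sigma + \Gamma)}{\det \Sigma}.
\]
Three facts then hold with constants that do not depend on the dimension. A second derivative in one direction uses up the smoothing in this direction only, and at most doubles \(N\). Multiplication by a H\"older function of \(m\) new functionals costs a bounded factor on the scale \(N^\lambda\), provided \(\lambda > 0\) is small. Finally, the size of the second derivative is controlled by the time derivative of \(\log N\). The determinant identity behind the last fact is familiar from least squares estimation, see \cite{LW}.

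The results have three limitations. Our continuity theorem requires the volatility to be certain, and we leave open the case where it is both uncertain and merely H\"older continuous. We do not address uniqueness of viscosity solutions. For the heat equation, our localization needs a compact spatial domain.

The paper is organized as follows. Section \ref{sec: setting} contains the setting. The uniqueness theorems are stated in Section \ref{sec: MP} and the results on the value function in Section \ref{sec: value}. All proofs come afterwards. Section \ref{sec: core} contains the central estimate, Section \ref{sec: loc} the localization, Section \ref{sec: appl} the applications of the general uniqueness theorem, and Section \ref{sec: reg} the regularity of \(\cC\) and \(v\).

\section{The Setting} \label{sec: setting}

Fix \(d, m \in \bN\). Let \(\Omega := C(\bR_+; \bR^d)\) carry the local uniform topology, the coordinate process \(X\) and the raw filtration \((\cF_t)_{t \geq 0}\) generated by \(X\). We write \(\omega^t := \omega(\cdot \wedge t)\). For a stopping time \(\rho\), the \(\sigma\)-field \(\cF_\rho\) is generated by the stopped path \(X^\rho\). Sets of probability measures carry the weak topology. We denote the Euclidean norm of vectors and matrices by \(\|\cdot\|\), the transpose by a star, and the symmetric positive semidefinite \(d \times d\) matrices by \(\bS\).

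Let \(F\) be a compact metrizable space. Let \(b \colon F \times \bR_+ \times \Omega \to \bR^d\) and \(a \colon F \times \bR_+ \times \Omega \to \bS\) be Borel functions that are predictable for each fixed \(f \in F\), and put
\[
\Theta(t,\omega) := \big\{ (b(f,t,\omega), a(f,t,\omega)) \colon f \in F \big\}.
\]
Following \cite{CN}, we let \(\cC(t,\omega)\) be the set of probability measures \(P\) with \(P(X^t = \omega^t) = 1\) under which \(X_{\cdot + t}\) is a semimartingale with absolutely continuous characteristics, whose densities belong to \(\Theta(\cdot + t, X)\) almost everywhere with respect to \(ds \otimes P\). The next condition collects the basic hypotheses of \cite{CN}.

\begin{condition}[Continuity, Growth and Convexity] \label{cond: basic}
The functions \(b\) and \(a\) are continuous, the sets \(\Theta(t,\omega)\) are convex, and for every \(T > 0\) there is a constant \(C_T\) with
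\[
\|b(f,t,\omega)\|^2 + \tr\big[a(f,t,\omega)\big] \leq C_T \Big( 1 + \sup_{s \leq t} \|\omega(s)\|^2 \Big), \qquad f \in F, \ t \leq T, \ \omega \in \Omega.
\]
\end{condition}

Let \(U\) be a compact metric space with a Borel probability measure \(\mu\), and set \(S := \bR_+ \times U\). We equip \(S\) with the measure \(ds\, \mu(dx)\). On first reading, one may take \(U\) to be a single point. We fix a Borel function \(\sa \colon S \times \bR^m \to \bS\).

\begin{condition}[Ellipticity and H\"older Continuity] \label{cond: holder}
For every \(R > 0\) there are \(\kappa, \beta \in (0,1]\) and \(L > 0\) such that
\[
\kappa \Id \leq \sa(z,p) \leq \kappa^{-1} \Id, \qquad \|\sa(z,p) - \sa(z,p')\| \leq L \|p - p'\|^\beta,
\]
whenever \(z \in [0,R] \times U\) and \(\|p\|, \|p'\| \leq R\).
\end{condition}

\begin{condition}[Linear Memory] \label{cond: memory}
For every \(z = (t,x) \in S\) there is a continuous linear map \(\ell_z \colon \Omega \to \bR^m\) with \(\ell_z(\omega) = \ell_z(\omega^t)\), and \(z \mapsto \ell_z(\omega)\) is continuous for every \(\omega \in \Omega\). The volatility does not depend on \(f\) and is given by
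\[
a(t,\omega) = \int_U \sa\big(t, x, \ell_{t,x}(\omega)\big) \, \mu(dx).
\]
\end{condition}

By the uniform boundedness principle, Condition \ref{cond: memory} implies
\begin{equation} \label{eq: ell bound}
\|\ell_{t,x}(\omega)\| \leq C_T \sup_{s \leq t} \|\omega(s)\|, \qquad t \leq T, \ x \in U, \ \omega \in \Omega.
\end{equation}

\begin{example}
\quad
\begin{enumerate}
\item[(i)] If \(U\) is a point, we obtain \eqref{eq: intro a}. Possible functionals are the present value \(\omega(t)\), the delays \(\int \omega((t-r)^+)\, \pi(dr)\) for any finite signed measure \(\pi\) on \(\bR_+\), and the averages \(\int_0^t k(t,s) \omega(s)\, ds\) for any continuous \(k\).
\item[(ii)] Taking \(U = [0,r]\) gives the nonlinear distributed delay
\[
a(t,\omega) = \int_{[0,r]} \sa\big(t, x, \omega(t), \omega((t-x)^+)\big) \, \mu(dx).
\]
\end{enumerate}
\end{example}

\section{The Martingale Problem} \label{sec: MP}

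\subsection{Semimartingales with linear memory}

By a \emph{drift} we mean a predictable process \(\fb\) such that \(\int_0^t \|\fb_s\|^2 ds < \infty\) for every \(t\) and along every path.

\begin{definition}
Take \((t,\omega) \in \bR_+ \times \Omega\), an \(\bR^d\)-valued drift \(\fb\) and a stopping time \(\rho\) with values in \([t,\infty]\). A probability measure \(P\) on \(\Omega\) \emph{solves the martingale problem \((\fb,a)\) from \((t,\omega)\) up to \(\rho\)} if \(P(X^t = \omega^t) = 1\) and
\[
X_{s \wedge \rho} - X_t - \int_t^{s \wedge \rho} \fb_r \, dr, \qquad s \geq t,
\]
is a local \(P\)-martingale with quadratic covariation \(\int_t^{s \wedge \rho} a(r,X)\, dr\).
\end{definition}

\begin{theorem}[Uniqueness] \label{theo: unique}
Assume that the Conditions \ref{cond: holder} and \ref{cond: memory} hold. Any two solutions of the martingale problem \((\fb,a)\) from \((t,\omega)\) up to \(\rho\) coincide on \(\cF_\rho\). In particular, for \(\rho = \infty\) there is at most one solution.
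\end{theorem}

\begin{remark}
Ellipticity cannot be dropped, as Girsanov's equation \(dX_t = |X_t|^{1/4} dW_t\) shows. Pathwise uniqueness can fail under our assumptions, even for one-dimensional diffusions, see \cite{barlow}. Theorem \ref{theo: unique} does not contain \cite[Theorem 2.1]{KS}, which needs no structure like Condition \ref{cond: memory} for exponents above \(1/2\).
\end{remark}

\subsection{Singular kernels and infinite dimensional noise} \label{sec: general}

Theorem \ref{theo: unique} is a special case of a more general result. As in the weak theory of Volterra equations from \cite{ACLP}, we pose a martingale problem for a pair, consisting of a driving semimartingale and its linear functionals.

Let \(\sH\) be a closed subspace of \(L^2(\mu; \bR^d)\), with scalar product \(\langle \cdot, \cdot \rangle\) and an orthonormal basis \((e_i)_{i \in I}\). For a bounded Borel function \(c \colon U \to \bS\), define the nonnegative operator \(\Op(c)\) on \(\sH\) by
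\[
\langle \Op(c) h, h' \rangle := \int_U h(x)^* c(x) h'(x) \, \mu(dx).
\]
Let \(\Omega^* := C(\bR_+; \bR^I) \times C(S; \bR^m)\). This is a Polish space of continuous paths with values in \(\bR^I \times C(U; \bR^m)\). We denote its coordinate process by \((X,Y)\) and its raw filtration by \((\cF^*_t)_{t \geq 0}\), and we put
\[
A_s := \Op\big( \sa(s, \cdot\,, Y_{s,\cdot}) \big).
\]
We fix an \(\sH\)-valued drift \(\fb\) on \(\Omega^*\), a Borel function \(y \colon S \to \bR^m\) and a locally bounded Borel map
\[
S \ni z \mapsto K_z \in L^2(\bR_+; \sH)^m
\]
such that \(K_{t,x}\) vanishes after time \(t\).

\begin{definition} \label{def: general}
Let \(\rho\) be a stopping time on \(\Omega^*\) with values in \([0,\infty]\). A probability measure \(P\) on \(\Omega^*\) \emph{solves the martingale problem \((\fb,\sa,K,y)\) up to \(\rho\)} if the following two properties hold:
\begin{enumerate}
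\item[\textup{(a)}] the processes \(M^i := X^i_{\cdot \wedge \rho} - \int_0^{\cdot \wedge \rho} \langle \fb_s, e_i \rangle\, ds\), \(i \in I\), are local \(P\)-martingales starting at zero, with
\[
[M^i, M^j] = \int_0^{\cdot \wedge \rho} \langle A_s e_i, e_j \rangle \, ds;
\]
\item[\textup{(b)}] for every \(z = (t,x) \in S\), we have \(P\)-a.s. on \(\{t \leq \rho\}\), componentwise,
\[
Y_z = y(z) + \int_0^t \langle K_z(s), \fb_s \rangle \, ds + \int_0^t \langle K_z(s), dM_s \rangle.
\]
\end{enumerate}
\end{definition}

Here \(\int \langle h, dM \rangle := \sum_i \int \langle h, e_i \rangle\, dM^i\). Under Condition \ref{cond: holder} the process \(A\) is locally bounded, so this integral exists for every predictable \(\sH\)-valued \(h\) with locally square integrable paths.

\begin{theorem}[Uniqueness for General Kernels] \label{theo: general}
Assume that Condition \ref{cond: holder} holds. Any two solutions of the martingale problem \((\fb,\sa,K,y)\) up to \(\rho\) coincide on \(\cF^*_\rho\).
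\end{theorem}

In the following two corollaries, solutions may live on different filtered probability spaces.

\begin{corollary}[Stochastic Volterra Equations] \label{coro: volterra}
Let \(K \colon \bR_+^2 \to \bR^{m \times d}\) be Borel with
\[
\sup_{t \leq T} \int_0^t \|K(t,s)\|^2 ds < \infty, \qquad T > 0.
\]
Let \(y \colon \bR_+ \to \bR^m\), \(b \colon \bR_+ \times \bR^m \to \bR^d\) and \(\sigma \colon \bR_+ \times \bR^m \to \bR^{d \times r}\) be Borel. Suppose that \(b\) is locally bounded and that \(\sigma \sigma^*\) satisfies Condition \ref{cond: holder}. Then all continuous adapted solutions of
\[
Y_t = y(t) + \int_0^t K(t,s) \big( b(s,Y_s)\, ds + \sigma(s,Y_s)\, dW_s \big),
\]
where \(W\) is an \(r\)-dimensional Brownian motion, have the same law.
\end{corollary}

Let \(G_t(x,x')\) be the heat kernel on \([0,1]\) with Dirichlet, Neumann or periodic boundary conditions, and let \(G_t\) also denote the associated semigroup.

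\begin{corollary}[Stochastic Heat Equation] \label{coro: heat}
Let \(u_0 \colon [0,1] \to \bR^d\) be continuous. Let \(b\) and \(\sigma\) be Borel functions on \(\bR_+ \times [0,1] \times \bR^d\) with values in \(\bR^d\) and \(\bR^{d \times r}\). Suppose that \(b\) is locally bounded and that \(\sigma \sigma^*\) satisfies Condition \ref{cond: holder} with \(U = [0,1]\). Then all continuous adapted solutions of
\[
u(t,x) = G_t u_0(x) + \int_0^t \! \int_0^1 G_{t-s}(x,x') \Big( b\big(s,x',u(s,x')\big)\, dx' ds + \sigma\big(s,x',u(s,x')\big)\, W(ds,dx') \Big),
\]
where \(W\) is an \(\bR^r\)-valued space-time white noise, have the same law.
\end{corollary}

\section{The Value Function} \label{sec: value}

Fix \(T > 0\) and a bounded continuous \(\psi \colon \Omega \to \bR\) with \(\psi(\omega) = \psi(\omega^T)\). The value function \(v(t,\omega) = \sup_{P \in \cC(t,\omega)} E^P[\psi]\) is associated with the path-dependent equation
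\begin{equation} \label{eq: PPDE}
\dot{\partial} v + \sup_{f \in F} \Big\{ \langle \nabla v, b(f,\cdot) \rangle + \tfrac{1}{2} \tr\big[ \nabla^2 v \, a(f,\cdot) \big] \Big\} = 0 \ \text{ on } [0,T) \times \Omega, \qquad v(T,\cdot) = \psi,
\end{equation}
where \(\dot{\partial}\) and \(\nabla\) are the horizontal and the vertical derivative. Viscosity solutions are understood as in \cite[Definition 4.2]{CN}. We use the following facts.

\begin{proposition}[Criens and Niemann] \label{prop: CN}
Under Condition \ref{cond: basic}, the correspondence \(\cC\) is upper hemicontinuous with nonempty compact values. If it is also lower hemicontinuous, then \(v\) is a continuous viscosity solution of \eqref{eq: PPDE}.
\end{proposition}

This combines Lemma 2.10 and the Theorems 4.3 and 4.4 in \cite{CN}. Hemicontinuity is formulated there for the set \(\mathcal{R}(t,\omega)\) of laws of \(X_{\cdot + t}\) under the measures in \(\cC(t,\omega)\). The two formulations are equivalent, because each correspondence is the image of the other under a jointly continuous map, see \cite[Lemmata 6.2, 7.1, 7.2 and Corollary 7.7]{CN}.

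\begin{theorem}[Continuity of \(\cC\) and the Value Function] \label{theo: continuity}
Assume that the Conditions \ref{cond: basic}, \ref{cond: holder} and \ref{cond: memory} hold. Then \(\cC\) is continuous and \(v\) is a continuous viscosity solution of \eqref{eq: PPDE}.
\end{theorem}

The next result says that these nonlinear semimartingales are stable under misspecification of the coefficients. The perturbed volatilities may be uncertain or degenerate, and they may depend on the path in any continuous way.

\begin{theorem}[Stability] \label{theo: stability}
Let \((b_\theta, a_\theta)\), \(\theta \in [0,1]\), be coefficients that are jointly continuous in \((\theta,f,t,\omega)\) and satisfy Condition \ref{cond: basic} with constants independent of \(\theta\). Assume that the Conditions \ref{cond: holder} and \ref{cond: memory} hold for \(a_0\). Then the associated maps \((\theta,t,\omega) \mapsto \cC_\theta(t,\omega)\) and \((\theta,t,\omega) \mapsto v_\theta(t,\omega)\) are continuous at every point with \(\theta = 0\).
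\end{theorem}

\section{Small Perturbations of a Deterministic Volatility} \label{sec: core}

In this section we prove uniqueness when the volatility is close to a deterministic one in a H\"older norm. We state the result for sequences of approximate solutions, because this form allows us to localize without an existence theorem.

\subsection{Approximate solutions}

Fix \(0 \leq t_0 < T\) and put \(\cH := L^2([0,T]; \sH)\). We identify \(h \in \cH^k\) with a Borel function \(h \colon [0,T] \times U \to \bR^{k \times d}\).

A \emph{martingale field with density \(c\)} is a family \(M = (M^i)_{i \in I}\) of continuous martingales on \([0,T]\), defined on some filtered probability space, such that \(M_0 = 0\) and
\[
[M^i, M^j] = \int_0^\cdot \langle \Op(c_{s,\cdot}) e_i, e_j \rangle \, ds.
\]
Here \(c = (c_{s,x})\) is bounded, \(\bS\)-valued and progressively measurable, jointly with \(x\). For \(h \in \cH^k\), the process \(M(h) := \int_0^\cdot \langle h, dM \rangle\) is an \(\bR^k\)-valued square integrable martingale with quadratic covariation \(\int_0^\cdot \int_U h c h^* d\mu\, ds\).

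We fix a version of this integral once and for all. Take a dense sequence in \(\cH\) of step functions with values in the linear span of \((e_i)_{i \in I}\), and let \(\pi_n h\) be its first element within distance \(2^{-n}\) of \(h\). For a path \(\mathsf{x} \in C([0,T]; \bR^I)\), set
\begin{equation} \label{eq: version}
\mathsf{x}_t(h) := \lim_{n \to \infty} \int_0^t \langle \pi_n h, d\mathsf{x} \rangle
\end{equation}
if this limit of finite sums exists, and \(\mathsf{x}_t(h) := 0\) otherwise. This is a Borel function of \((t,h,\mathsf{x})\) which depends on \(\mathsf{x}\) only through \(\mathsf{x}^t\). For a martingale field and a fixed \(h\), Doob's inequality and the Borel--Cantelli lemma show that the sums converge a.s., uniformly in \(t\), to the stochastic integral.

For a function \(\varphi\) on \(\bR^m\) and \(\gamma \in (0,1]\), we write
\[
\|\varphi\|_\gamma := \sup_p \|\varphi(p)\| + \sup_{p \neq p'} \frac{\|\varphi(p) - \varphi(p')\|}{\|p - p'\|^\gamma}.
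\]
Let \(K\) be as in Section \ref{sec: general}. Let \(\oa(z)\) and \(\varphi(z,p)\) be Borel functions of \(z \in (t_0,T] \times U\) and \(p \in \bR^m\), with values in the symmetric \(d \times d\) matrices.

\begin{definition}
A sequence \((M^n)_{n \in \bN}\) of martingale fields is an \emph{approximate solution} if the densities \(c^n\) are uniformly bounded, vanish on \([0,t_0] \times U\), and satisfy
\begin{equation} \label{eq: approx}
E\Big[ \big\| c^n_z - \oa(z) - \varphi\big(z, M^n_s(K_z)\big) \big\| \Big] \to 0
\end{equation}
for almost all \(z = (s,x) \in (t_0,T] \times U\).
\end{definition}

\begin{proposition} \label{prop: core}
For all \(\kappa, \gamma \in (0,1]\) and \(\varrho > 0\) there is an \(\epsilon = \epsilon(d,m,\kappa,\gamma,\varrho) > 0\) with the following property. Suppose that
\[
\kappa \Id \leq \oa(z) \leq \kappa^{-1} \Id, \qquad \|K_z\|_{\cH^m} \leq \varrho, \qquad \|\varphi(z,\cdot)\|_\gamma \leq \epsilon
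\]
for all \(z \in (t_0,T] \times U\). If \((M^n)\) and \((\widetilde{M}^n)\) are approximate solutions, then
\[
E\big[ g(M^n_T(h)) \big] - E\big[ g(\widetilde{M}^n_T(h)) \big] \to 0
\]
for all \(k \in \bN\), all \(h \in \cH^k\) and all bounded Lipschitz functions \(g \colon \bR^k \to \bR\).
\end{proposition}

\subsection{Two lemmata on Gaussian smoothing}

For a positive definite \(k \times k\) matrix \(\Sigma\) and a bounded Borel function \(g\) on \(\bR^k\), let \(\Phi_\Sigma g\) be the convolution of \(g\) with the centered Gaussian density with covariance \(\Sigma\). The first lemma shows that a second directional derivative can be paid for with a rank one part of \(\Sigma\). Its constants do not depend on \(k\).

\begin{lemma} \label{lem: rank one}
Let \(|g| \leq 1\) and \(\xi \in \bR^k \setminus \{0\}\). Set
\[
q := \xi^* \Sigma^{-1} \xi, \qquad \Sigma' := \Sigma - \frac{\xi \xi^*}{2q}.
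\]
Then \(\Sigma'\) is positive definite, \(\Sigma' \leq \Sigma\) and \(\det \Sigma' = \frac{1}{2} \det \Sigma\). Moreover, there is a Borel function \(g'\) with \(|g'| \leq 1\) such that
\[
\xi^* \big(\nabla^2 \Phi_\Sigma g\big) \xi = 4 q \, \Phi_{\Sigma'} g'.
\]
\end{lemma}

\begin{proof}
With the unit vector \(w := q^{-1/2} \Sigma^{-1/2} \xi\), we have \(\Sigma' = \Sigma^{1/2} (\Id - \frac{1}{2} w w^*) \Sigma^{1/2}\). This gives the claims on \(\Sigma'\). Let \(Z\) be a standard normal random variable. Then
\[
\Phi_\Sigma g(p + r \xi) = E\big[ \Phi_{\Sigma'} g\big( p + (r + Z/\sqrt{2q}) \xi \big) \big], \qquad r \in \bR.
\]
We differentiate twice at \(r = 0\), placing the derivatives on the density of \(r + Z/\sqrt{2q}\), and obtain
\[
\xi^* \big(\nabla^2 \Phi_\Sigma g(p)\big) \xi = 2q \, E\big[ (Z^2 - 1) \, \Phi_{\Sigma'} g\big( p + Z \xi/\sqrt{2q} \big) \big].
\]
Thus we can take \(g'(p) := \frac{1}{2} E[ (Z^2 - 1) g(p + Z\xi/\sqrt{2q}) ]\), because \(E[|Z^2 - 1|] \leq 2\).
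\end{proof}

The second lemma is a form of the Littlewood--Paley decomposition.

\begin{lemma} \label{lem: LP}
There is a constant \(C = C(m,\gamma)\) such that every \(\varphi \colon \bR^m \to \bR\) with \(\|\varphi\|_\gamma < \infty\) can be written as a uniformly convergent series
\[
\varphi = \sum_{l = 0}^\infty \Phi_{4^{-l} \Id} \, \varphi_l, \qquad \sup |\varphi_l| \leq C 2^{-\gamma l} \|\varphi\|_\gamma.
\]
\end{lemma}

\begin{proof}
Take an even real function \(\chi \in C_c^\infty(\bR^m)\) with \(\chi(0) = 1\). Let \(\vartheta_0\) and \(\vartheta\) be the Schwartz functions with Fourier transforms \(e^{\|\zeta\|^2/2} \chi(\zeta)\) and \(e^{\|\zeta\|^2/2} (\chi(\zeta) - \chi(2\zeta))\). Define \(\varphi_0 := \vartheta_0 * \varphi\) and \(\varphi_l := (2^{lm} \vartheta(2^l \cdot)) * \varphi\) for \(l \geq 1\). The bound for \(l = 0\) is clear. For \(l \geq 1\), we use that \(\vartheta\) has integral zero to get
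\[
|\varphi_l(p)| \leq \int |\vartheta(r)| \, |\varphi(p - 2^{-l} r) - \varphi(p)| \, dr \leq C 2^{-\gamma l} \|\varphi\|_\gamma.
\]
The sum over \(l \leq n\) telescopes to the convolution of \(\varphi\) with the kernel whose Fourier transform is \(\chi(2^{-n} \zeta)\). These kernels form an approximate identity, and \(\varphi\) is bounded and uniformly continuous. Hence the partial sums converge uniformly to \(\varphi\).
\end{proof}

\subsection{Proof of Proposition \ref{prop: core}}

Throughout the proof, \(C\) denotes constants that depend only on \(d, m, \kappa, \gamma\) and \(\varrho\).

\emph{Step 1: Tests and their weights.}
A \emph{test} is a tuple \((t,h,\Sigma,g)\), where \(t \in [t_0,T]\) and, for some \(k \in \bN\), we have \(h \in \cH^k\), a positive definite \(k \times k\) matrix \(\Sigma\) and a Borel function \(g \colon \bR^k \to [-1,1]\). We define
\[
\Gamma_t(h) := \int_{t_0}^t \! \int_U h \, \oa \, h^* \, d\mu \, ds, \qquad N(t,h,\Sigma) := \frac{\det(\Sigma + \Gamma_t(h))}{\det \Sigma} \geq 1,
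\]
and
\[
\Delta(t,h,\Sigma,g) := \limsup_{n \to \infty} \Big| E\big[ \Phi_\Sigma g(M^n_t(h)) \big] - E\big[ \Phi_\Sigma g(\widetilde{M}^n_t(h)) \big] \Big|.
\]
Put \(\lambda := \gamma/(4m)\) and
\[
\Delta^* := \sup \frac{\Delta(t,h,\Sigma,g)}{N(t,h,\Sigma)^\lambda} \leq 2,
\]
where the supremum runs over all tests of all dimensions \(k\). We will prove that
\begin{equation} \label{eq: goal}
\Delta^* \leq C \epsilon \Delta^*.
\end{equation}
If \(C \epsilon < 1\), this gives \(\Delta^* = 0\). The proposition then follows, because a bounded Lipschitz function \(g\) is the uniform limit of \(\Phi_{\delta \Id}\, g\) as \(\delta \searrow 0\).

\emph{Step 2: It\^o's formula.}
Fix a test \((t,h,\Sigma,g)\). For \(s \in [t_0,t]\), set
\[
\Sigma_s := \Sigma + \Gamma_t(h) - \Gamma_s(h), \qquad N_s := \frac{\det \Sigma_{t_0}}{\det \Sigma_s}.
\]
The function \(s \mapsto N_s\) is absolutely continuous, with \(N_{t_0} = 1\) and \(N_t = N(t,h,\Sigma)\). By Jacobi's formula,
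\begin{equation} \label{eq: jacobi}
\frac{d}{ds} \log N_s = \int_U \tr\big[ \Sigma_s^{-1} (h \, \oa \, h^*)(s,x) \big] \, \mu(dx) \quad \text{for a.a. } s.
\end{equation}
The map \((\Sigma,p) \mapsto \Phi_\Sigma g(p)\) is smooth, with bounded derivatives as long as \(\Sigma\) stays in a compact set of positive definite matrices. Its derivative with respect to \(\Sigma\) in the direction of a symmetric matrix \(B\) is \(\frac{1}{2} \tr[B \nabla^2 \Phi_\Sigma g]\). Hence It\^o's formula, applied to \(s \mapsto \Phi_{\Sigma_s} g(M^n_s(h))\), gives
\begin{equation} \label{eq: ito}
E\big[ \Phi_\Sigma g(M^n_t(h)) \big] = \Phi_{\Sigma_{t_0}} g(0) + \frac{1}{2} \int_{t_0}^t \! \int_U J_n(s,x) \, \mu(dx) \, ds,
\end{equation}
where, for \(z = (s,x)\),
\[
J_n(z) := E\Big[ \tr\Big[ \big(c^n_z - \oa(z)\big) \, h(z)^* \, \nabla^2 \Phi_{\Sigma_s} g\big(M^n_s(h)\big) \, h(z) \Big] \Big].
\]
The same formula holds for \(\widetilde{M}^n\), with an integrand \(\widetilde{J}_n\) and the same first term. Both integrands are bounded by a multiple of the integrable function \(\|h(z)\|^2\), uniformly in \(n\). Fatou's lemma yields
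\begin{equation} \label{eq: fatou}
\Delta(t,h,\Sigma,g) \leq \frac{1}{2} \int_{t_0}^t \! \int_U \limsup_{n \to \infty} \big| J_n - \widetilde{J}_n \big|(s,x) \, \mu(dx) \, ds.
\end{equation}

\emph{Step 3: The integrand is a series of tests.}
Choose unit vectors \(w_j \in \bR^d\), \(1 \leq j \leq d(d+1)/2\), such that the matrices \(w_j w_j^*\) form a basis of the symmetric matrices. Write \(\varphi = \sum_j \varphi^j w_j w_j^*\), so that \(\|\varphi^j(z,\cdot)\|_\gamma \leq C \epsilon\). For \(z = (s,x)\), put
\[
\xi_j := h(z) w_j \in \bR^k, \qquad q_j(z) := \xi_j^* \Sigma_s^{-1} \xi_j.
\]
Fix a point \(z\) at which \eqref{eq: approx} holds for both sequences. As \(n \to \infty\),
\[
J_n(z) = \sum_j E\Big[ \varphi^j\big(z, M^n_s(K_z)\big) \, \xi_j^* \, \nabla^2 \Phi_{\Sigma_s} g\big(M^n_s(h)\big) \, \xi_j \Big] + o(1).
\]
We omit the terms with \(\xi_j = 0\). Apply Lemma \ref{lem: rank one} to \(\Sigma_s\) and \(\xi_j\), which gives \(\Sigma'_j\) and \(g'_j\). Apply Lemma \ref{lem: LP} to \(\varphi^j(z,\cdot)\), which gives functions \(\varphi^j_l\). Define
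\[
\widehat{h} := (h, K_z) \in \cH^{k+m}, \qquad \Sigma_{j,l} := \begin{pmatrix} \Sigma'_j & 0 \\ 0 & 4^{-l} \Id \end{pmatrix}, \qquad g_{j,l}(p,p') := g'_j(p) \, \varphi^j_l(p').
\]
Then \(|g_{j,l}| \leq C \epsilon 2^{-\gamma l}\) and
\begin{equation} \label{eq: series}
J_n(z) = \sum_j 4 q_j(z) \sum_{l=0}^\infty E\Big[ \Phi_{\Sigma_{j,l}} g_{j,l}\big( M^n_s(\widehat{h}) \big) \Big] + o(1).
\end{equation}
The same expansion, with the same deterministic data, holds for \(\widetilde{J}_n(z)\).

\emph{Step 4: The weights of the new tests.}
The positive definite matrix \(\Sigma_{j,l} + \Gamma_s(\widehat{h})\) has the diagonal blocks
\[
\Sigma'_j + \Gamma_s(h) \leq \Sigma_s + \Gamma_s(h) = \Sigma_{t_0}, \qquad 4^{-l} \Id + \Gamma_s(K_z) \leq \big( 4^{-l} + \varrho^2/\kappa \big) \Id.
\]
By Fischer's inequality (\cite[Theorem 7.8.5]{HJ}), its determinant is at most the product of the determinants of these blocks. Further, \(\det \Sigma_{j,l} = \frac{1}{2} 4^{-lm} \det \Sigma_s\) by Lemma \ref{lem: rank one}. Therefore
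\begin{equation} \label{eq: weight}
N\big(s, \widehat{h}, \Sigma_{j,l}\big) \leq 2 N_s \big( 1 + 4^l \varrho^2/\kappa \big)^m \leq C 4^{lm} N_s.
\end{equation}

\emph{Step 5: Conclusion.}
The series in \eqref{eq: series} converges uniformly in \(n\), and \(4^{lm\lambda} = 2^{\gamma l/2}\). By the definition of \(\Delta^*\) and \eqref{eq: weight}, for almost all \(z\),
\[
\limsup_{n \to \infty} \big| J_n - \widetilde{J}_n \big|(z) \leq \sum_j 4 q_j(z) \sum_{l=0}^\infty C \epsilon 2^{-\gamma l} \, \Delta^* \big( C 4^{lm} N_s \big)^\lambda \leq C \epsilon \Delta^* N_s^\lambda \sum_j q_j(z).
\]
Since \(\oa \geq \kappa w_j w_j^*\), we have \(\kappa q_j(z) \leq \tr[ \Sigma_s^{-1} (h \oa h^*)(z) ]\). Inserting this into \eqref{eq: fatou} and using \eqref{eq: jacobi}, we arrive at
\[
\Delta(t,h,\Sigma,g) \leq C \epsilon \Delta^* \int_{t_0}^t N_s^\lambda \, \frac{d}{ds} \log N_s \, ds \leq \frac{C \epsilon}{\lambda} \, \Delta^* \, N(t,h,\Sigma)^\lambda.
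\]
The test was arbitrary, so \eqref{eq: goal} holds. \qed

\section{Localization: Proof of Theorem \ref{theo: general}} \label{sec: loc}

Let \(P\) and \(Q\) be solutions up to \(\rho\). For \(R \in \bN\), put
\[
\rho_R := \rho \wedge R \wedge \inf\Big\{ t \geq 0 \colon \sup_{x \in U} \|Y_{t,x}\| + \int_0^t \|\fb_s\|^2 ds \geq R \Big\}.
\]
As \(R \to \infty\), the path stopped at \(\rho_R\) converges to the path stopped at \(\rho\). We may therefore fix \(R\) and assume that \(\rho = \rho_R\). Set \(T := R\). Let \(\kappa, \beta, L\) be the constants from Condition \ref{cond: holder} for the radius \(R + 1\), and let \(\varrho > 0\) bound \(\|K_z\|\) on \([0,T] \times U\).

\emph{Step 1: Removing the drift.}
Before time \(\rho\) we have \(\kappa \Id \leq A \leq \kappa^{-1} \Id\). Hence \(H_s := A_s^{-1} \fb_s \1_{\{0 < s \leq \rho\}}\) satisfies \(\int_0^T \langle A H, H \rangle\, ds \leq R/\kappa\). By Novikov's criterion,
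\[
dP^\circ := \exp\Big( - \int_0^T \langle H, dM \rangle - \frac{1}{2} \int_0^T \langle A H, H \rangle \, ds \Big) \, dP
\]
defines a probability measure equivalent to \(P\). By Girsanov's theorem, under \(P^\circ\) the stopped process \(X^\rho\) is a martingale field with density \(\sa(z,Y_z) \1_{\{s < \rho\}}\). With the version \eqref{eq: version}, part (b) of Definition \ref{def: general} says that, for every \(z = (s,x)\) with \(s \leq T\),
\begin{equation} \label{eq: Y no drift}
Y_z = y(z) + X^\rho_s(K_z) \quad \text{a.s. on } \{s \leq \rho\}.
\end{equation}
Conversely,
\[
\frac{dP}{dP^\circ} = \exp\Big( \int_0^T \langle H, dX^\rho \rangle - \frac{1}{2} \int_0^T \langle A H, H \rangle \, ds \Big).
\]
This density has an \(\cF^*_\rho\)-measurable version that is determined by the restriction of \(P^\circ\) to \(\cF^*_\rho\). Define \(Q^\circ\) in the same way. It suffices to prove that \(P^\circ = Q^\circ\) on \(\cF^*_\rho\).

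\emph{Step 2: Freezing the volatility.}
Put \(\gamma := \beta/2\) and let \(\epsilon\) be the constant from Proposition \ref{prop: core}. For \(\eta \in (0,1]\) and \(\|p\| \leq R\), let \(\Pi_p\) be the projection of \(\bR^m\) onto the closed ball with center \(p\) and radius \(\eta\). We have \(\|\Pi_p r - \Pi_p r'\| \leq \|r - r'\| \wedge 2\eta\), and consequently
\[
\big\| \sa(z, \Pi_p \, \cdot\,) - \sa(z,p) \big\|_\gamma \leq L \eta^\beta + L (2\eta)^{\beta/2}, \qquad z \in [0,T] \times U.
\]
We fix \(\eta\) so small that the right hand side is at most \(\epsilon\). Define stopping times by \(\tau_0 := 0\) and
\[
\tau_{k+1} := \rho \wedge \inf\Big\{ t \geq \tau_k \colon \sup_{x \in U} \|Y_{t,x} - Y_{\tau_k,x}\| \geq \eta \Big\}.
\]
Every path of \(Y\) is uniformly continuous on \([0,T] \times U\), so along every path \(\tau_k = \rho\) for all large \(k\). Thus it suffices to prove by induction that \(P^\circ = Q^\circ\) on \(\cF^*_{\tau_k}\). For \(k = 0\) this holds because, under both measures, a.s. \(X_0 = 0\) and \(Y_{0,x} = y(0,x)\) for all \(x\) in a countable dense set \(U_0 \subset U\).

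\emph{Step 3: Conditioning.}
Assume the claim for some \(k\), and write \(\tau := \tau_{k+1}\). From now on, let \(M := X^\tau - X^{\tau_k}\). The sums in \eqref{eq: version} are additive in the path and converge uniformly in time. Hence \eqref{eq: Y no drift} implies, for each \(z = (s,x)\) and under both measures, that
\begin{equation} \label{eq: split}
Y_z = y(z) + X_{\tau_k}(K_z) + M_s(K_z) \quad \text{a.s. on } \{\tau_k < s \leq \tau\}.
\end{equation}
Both sides are jointly Borel in \(z\) and the path.

Let \(P_\omega\) and \(Q_\omega\) be regular conditional probabilities of \(P^\circ\) and \(Q^\circ\) given \(\cF^*_{\tau_k}\). For \(\omega \in \Omega^*\), put \(t_0 := \tau_k(\omega)\) and \(y^\omega(z) := y(z) + X_{t_0}(K_z)(\omega)\). For all \(\omega\) outside an \(\cF^*_{\tau_k}\)-measurable set that is null for both measures, the following statements hold under \(P_\omega\) and under \(Q_\omega\):
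\begin{enumerate}
\item[(i)] the path a.s. agrees with \(\omega\) on \([0,t_0]\);
\item[(ii)] \(M\) is a martingale field with density \(\sa(z,Y_z) \1_{\{t_0 < s \leq \tau\}}\);
\item[(iii)] for almost every \(z = (s,x)\), and for every \(z\) with \(s \in \mathbb{Q}\) and \(x \in U_0\), we have \(Y_z = y^\omega(z) + M_s(K_z)\) a.s. on \(\{t_0 < s \leq \tau\}\).
\end{enumerate}
Statement (ii) is the stability of the martingale property under conditioning (\cite[Theorem 1.2.10]{SV}), applied to the countably many martingales \(M^i\) and \(M^i M^j - [M^i,M^j]\). Statement (iii) follows from \eqref{eq: split} and Fubini's theorem.

Fix such an \(\omega\). The induction step is complete once we show that \(P_\omega = Q_\omega\) on \(\cF^*_\tau\). If \(t_0 = \rho(\omega)\), this follows from (i). Otherwise, \(t_0 < T\) and the points \(p_x := Y_{t_0,x}(\omega)\) have norm at most \(R\). For \(z = (s,x) \in (t_0,T] \times U\) and \(r \in \bR^m\), define
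\[
\oa(z) := \sa(z,p_x), \qquad \varphi(z,r) := \sa\big(z, \Pi_{p_x}(y^\omega(z) + r)\big) - \oa(z).
\]
By Step 2, these functions satisfy the assumptions of Proposition \ref{prop: core}. Moreover, \(\kappa \Id \leq \oa + \varphi \leq \kappa^{-1} \Id\). By (iii) and the definition of \(\tau\), for almost every \(z\),
\begin{equation} \label{eq: before tau}
\sa(z,Y_z) = \oa(z) + \varphi\big(z, M_s(K_z)\big) \quad \text{a.s. on } \{t_0 < s \leq \tau\}.
\end{equation}

\emph{Step 4: Continuation after \(\tau\).}
Take the product of \((\Omega^*, P_\omega)\) with a space that carries a cylindrical Brownian motion \(W\) on \(\sH\), and use the product filtration. For \(n \in \bN\), define \(M^n\) and \(c^n\) by
\[
M^{n,i}_t := M^i_t + \int_0^t \1_{\{s > \tau\}} \big\langle \Op(c^n_{s,\cdot})^{1/2} e_i, dW_s \big\rangle,
\]
\[
c^n_z := \sa(z,Y_z) \1_{\{t_0 < s \leq \tau\}} + \Big( \oa(z) + \varphi\big(z, M^n_{(s - 1/n)^+}(K_z)\big) \Big) \1_{\{s > \tau\}}.
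\]
Because of the delay, these equations are solved by recursion over intervals of length \(1/n\). The process \(M^n\) is a martingale field with density \(c^n \leq \kappa^{-1} \Id\), and it agrees with \(M\) up to time \(\tau\). By \eqref{eq: before tau}, for almost every \(z\), the expectation in \eqref{eq: approx} is at most
\[
\epsilon \, E\Big[ \big\| M^n_s(K_z) - M^n_{(s-1/n)^+}(K_z) \big\|^\gamma \Big] \leq \epsilon \Big( \frac{1}{\kappa} \int_{(s-1/n)^+}^s \|K_z(r)\|^2 dr \Big)^{\gamma/2},
\]
which tends to zero. Thus \((M^n)\) is an approximate solution. The same construction for \(Q_\omega\) gives an approximate solution \((\widetilde{M}^n)\).

\emph{Step 5: Recovering the stopped path.}
Consider the countable list of coordinates
\[
X^i_s \ \text{ and } \ Y_{s,x}, \qquad s \in \mathbb{Q} \cap (t_0,T], \ i \in I, \ x \in U_0.
\]
Let \(V^n\) be the random sequence whose corresponding entries are
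\[
X^i_{t_0}(\omega) + M^{n,i}_s \ \text{ and } \ y^\omega(s,x) + M^n_s(K_{s,x}).
\]
Define \(\widetilde{V}^n\) from \(\widetilde{M}^n\) in the same way. We call a path \(\alpha \in \Omega^*\) \emph{compatible} with a sequence \(V\) if \(\alpha\) agrees with \(\omega\) on \([0,t_0]\) and every listed coordinate of \(\alpha\) with \(s \leq \tau(\alpha)\) equals the corresponding entry of \(V\). By (i) and (iii), the path \((X,Y)\) is a.s. compatible with \(V^n\).

Each entry of \(V^n\) is bounded in \(L^2\), uniformly in \(n\). Hence the laws of \(((X,Y),V^n)\) are tight for the product topology. The same holds for \(\widetilde{V}^n\). Along a common subsequence they converge to the laws of pairs \((\alpha,V)\) and \((\widetilde{\alpha},\widetilde{V})\), where \(\alpha\) has law \(P_\omega\) and \(\widetilde{\alpha}\) has law \(Q_\omega\).

Compatibility passes to the limit. Indeed, the first marginal does not depend on \(n\), and indicators of Borel sets can be approximated in \(L^1(P_\omega)\) by bounded continuous functions. So the expectations of \(\1_B(X,Y) f((X,Y),V^n)\) converge to that of \(\1_B(\alpha) f(\alpha,V)\) for every Borel set \(B\) and every bounded continuous \(f\). We apply this to \(B = \{s \leq \tau\}\), with \(f\) the distance, truncated at one, between a coordinate at time \(s\) and the corresponding entry.

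Every entry of \(V^n\) is a constant plus a variable of the form \(M^n_T(h)\). By Proposition \ref{prop: core}, the limits \(V\) and \(\widetilde{V}\) therefore have the same law. Taking \(\alpha\) and \(\widetilde{\alpha}\) conditionally independent given this sequence, we may assume that \(V = \widetilde{V}\). Then \(\alpha\) and \(\widetilde{\alpha}\) are a.s. compatible with the same sequence. By continuity they agree up to the time \(\tau(\alpha) \wedge \tau(\widetilde{\alpha})\), and Galmarino's test gives \(\tau(\alpha) = \tau(\widetilde{\alpha})\). Hence the two stopped paths coincide a.s., which means that \(P_\omega = Q_\omega\) on \(\cF^*_\tau\). \qed

\section{Proofs of Theorem \ref{theo: unique} and Corollaries \ref{coro: volterra} and \ref{coro: heat}} \label{sec: appl}

In each case we construct a pair of processes whose law solves a martingale problem from Definition \ref{def: general}. We use two standard observations. A continuous local martingale remains one in every smaller filtration to which it is adapted. Further, the stochastic integral of a deterministic function is a limit in probability of finite sums, so property (b) depends only on the law of the pair.

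\subsection{Proof of Theorem \ref{theo: unique}}

Denote the initial condition by \((t_0,\omega)\). By the Riesz representation theorem, for \(z = (t,x)\) there is an \(\bR^{m \times d}\)-valued measure \(\Lambda_z\) on \([0,t]\) with \(\ell_z(X) = \int \Lambda_z(dr) X_r\). Let \(P\) solve the martingale problem \((\fb,a)\) from \((t_0,\omega)\) up to \(\rho\). Integration by parts shows that, \(P\)-a.s. on \(\{t_0 \leq t \leq \rho\}\),
\begin{equation} \label{eq: ibp}
\ell_z(X) = \ell_z(\omega^{t_0}) + \int_{(t_0,t]} \Lambda_z(dr) (X_r - X_{t_0}) = \ell_z(\omega^{t_0}) + \int_{t_0}^t \Lambda_z((r,t]) \, dX_r.
\end{equation}
Let \(\sH \cong \bR^d\) be the space of constant functions on \(U\), with its standard basis. Then \(\Op(c) = \int c \, d\mu\). Define
\[
y(s,x) := \ell_{t_0+s,x}(\omega^{t_0}), \qquad K_{s,x}(r) := \Lambda_{t_0+s,x}\big((t_0 + r, t_0 + s]\big) \1_{\{r < s\}}.
\]
The map \(z \mapsto K_z\) is locally bounded by \eqref{eq: ell bound}. For \(h \in L^2(\bR_+; \bR^d)\), the vector \(\int K_{s,x}(r) h(r)\, dr\) is the value of \(\ell_{t_0+s,x}\) at the path \(t \mapsto \int_0^{(t - t_0)^+} h(r)\, dr\). Thus \(z \mapsto K_z\) is weakly continuous, and therefore Borel.

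We transfer \(\fb_{t_0 + \cdot}\) and \(\rho - t_0\) to \(\Omega^*\) by evaluating them at the path that follows \(\omega\) until \(t_0\) and then continues with the increments of the first component. By \eqref{eq: ibp} and Condition \ref{cond: memory}, the \(P\)-law of
\[
s \mapsto \big( X_{t_0+s} - X_{t_0}, \ \ell_{t_0+s,\cdot}(X) \big)
\]
solves the resulting martingale problem up to the transferred stopping time. None of the data depend on \(P\). By Theorem \ref{theo: general}, the law of \(X^\rho\) is the same for all solutions \(P\). \qed

\subsection{Proof of Corollary \ref{coro: volterra}}

Let \(U\) be a point, \(\sH := \bR^d\), \(\sa := \sigma \sigma^*\), \(\fb_s := b(s,Y_s)\) and \(K_t(s) := K(t,s) \1_{\{s < t\}}\). For a continuous solution \(Y\), put
\[
X := \int_0^\cdot b(s,Y_s)\, ds + \int_0^\cdot \sigma(s,Y_s)\, dW_s.
\]
The law of \((X,Y)\) solves the martingale problem \((\fb,\sa,K,y)\) with \(\rho = \infty\), and Theorem \ref{theo: general} applies. \qed

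\subsection{Proof of Corollary \ref{coro: heat}}

Let \(\mu\) be the Lebesgue measure on \(U = [0,1]\), \(\sH := L^2(\mu; \bR^d)\) and \(m := d\). Set
\[
\sa := \sigma \sigma^*, \qquad \fb_s := b(s, \cdot\,, Y_{s,\cdot}), \qquad y(t,x) := G_t u_0(x), \qquad K_{t,x}(s) := G_{t-s}(x,\cdot) \Id \1_{\{s < t\}}.
\]
The Borel map \(z \mapsto K_z\) is locally bounded, because \(\int_0^1 G_s(x,x')^2 dx' \leq C (1 + s^{-1/2})\). For a continuous solution \(u\), put
\[
X^i_t := \int_0^t \! \int_0^1 e_i(x)^* \Big( b\big(s,x,u(s,x)\big)\, dx\, ds + \sigma\big(s,x,u(s,x)\big)\, W(ds,dx) \Big).
\]
Property (a) for the pair \((X,u)\) is the covariation formula for white noise integrals. Property (b) is the equation for \(u\), with \(G_{t-s}(x,\cdot) \Id\) expanded in the basis \((e_i)_{i \in I}\). Hence Theorem \ref{theo: general} applies with \(\rho = \infty\). \qed

\section{The Regularity of \texorpdfstring{\(\cC\) and \(v\)}{C and v}: Proofs of Theorems \ref{theo: continuity} and \ref{theo: stability}} \label{sec: reg}

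We show that every model is a limit of solutions of well-posed martingale problems with continuous coefficients. Such solutions depend continuously on the data, and this gives lower hemicontinuity.

\subsection{Continuous feedback is dense}

In this subsection the Conditions \ref{cond: basic}, \ref{cond: holder} and \ref{cond: memory} are in force. The correspondence \(B(t,\omega) := \{ b(f,t,\omega) \colon f \in F \}\) is continuous with compact convex values. For a bounded continuous \(\fu \colon \bR_+ \times \Omega \to \bR^d\), let \(b^\fu(t,\omega)\) be the point of \(B(t,\omega)\) nearest to \(\fu(t,\omega^t)\). By Berge's maximum theorem (\cite[Theorem 17.31]{AB}), the predictable function \(b^\fu\) is continuous. Thus the single pair \((b^\fu, a)\) satisfies Condition \ref{cond: basic}. By Proposition \ref{prop: CN} and Theorem \ref{theo: unique}, the martingale problem \((b^\fu,a)\) from \((t,\omega)\) has exactly one solution \(P^\fu_{t,\omega}\), and this solution lies in \(\cC(t,\omega)\).

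\begin{lemma} \label{lem: dense}
For every \((t,\omega) \in \bR_+ \times \Omega\), the measures \(P^\fu_{t,\omega}\) are dense in \(\cC(t,\omega)\).
\end{lemma}

\begin{proof}
Take \(P \in \cC(t,\omega)\), and let \(b^P\) be a predictable version of its drift after time \(t\). By projecting onto \(B\), we may assume that \(b^P\) takes values in \(B\) everywhere. Predictability gives \(b^P(s,X) = b^P(s,X^s)\). On a Polish space with a finite measure, every Borel function is a limit in measure of bounded continuous functions. Hence there are bounded continuous \(\fu_n\) such that \(\fu_n(s,X^s) \to b^P(s,X)\) in measure with respect to \(e^{-s} \1_{\{s \geq t\}} ds \otimes P\). Projections onto convex sets are contractions, so \(b^{\fu_n} \to b^P\) in the same sense.

For \(R > t\), let \(\rho := R \wedge \inf\{ s \geq t \colon \|X_s\| \geq R \}\). On \([t,\rho]\), the processes \(b^P\), \(b^{\fu_n}\) and \(a^{-1}\) are \(P\)-a.s. bounded by a constant independent of \(n\). This follows from the Conditions \ref{cond: basic} and \ref{cond: holder} and from \eqref{eq: ell bound}. Let \(M\) be the local martingale part of \(X\) after time \(t\), put \(H^n := a^{-1} (b^{\fu_n} - b^P)\), and define
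\[
Z_n := \exp\Big( \int_t^\rho \langle H^n, dM \rangle - \frac{1}{2} \int_t^\rho \langle a H^n, H^n \rangle \, ds \Big).
\]
Then \(E^P[Z_n] = 1\) and \(Z_n \to 1\) in probability, so \(Z_n \to 1\) in \(L^1(P)\). By Girsanov's theorem, \(Z_n \, dP\) solves the martingale problem \((b^{\fu_n}, a)\) from \((t,\omega)\) up to \(\rho\). By Theorem \ref{theo: unique}, it coincides with \(P^{\fu_n}_{t,\omega}\) on \(\cF_\rho\). For every \(r > t\), we conclude that
\[
\sup_{D \in \cF_r} \big| P^{\fu_n}_{t,\omega}(D) - P(D) \big| \leq 2 E^P\big[ |Z_n - 1| \big] + P(\rho \leq r).
\]
Letting first \(n \to \infty\) and then \(R \to \infty\), we obtain \(P^{\fu_n}_{t,\omega} \to P\).
\end{proof}

\subsection{Proof of Theorem \ref{theo: stability}}

We first note that \((\theta,t,\omega) \mapsto \cC_\theta(t,\omega)\) is upper hemicontinuous with nonempty compact values. To see this, add a coordinate \(X^{d+1}\) with zero drift and zero volatility, and substitute \((X^{d+1}_0 \vee 0) \wedge 1\) for \(\theta\) in the coefficients. The enlarged system satisfies Condition \ref{cond: basic}. If the extra coordinate of the initial path is constant and equal to \(\theta\), then the models of the enlarged system are the products of the measures in \(\cC_\theta(t,\omega)\) with the point mass at this constant path. So the claim follows from Proposition \ref{prop: CN}. This argument does not use the Conditions \ref{cond: holder} and \ref{cond: memory}.

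Next, fix \((t_0,\omega_0)\) and an open set \(O\) of probability measures that meets \(\cC_0(t_0,\omega_0)\). Lemma \ref{lem: dense}, applied to \((b_0,a_0)\), gives a function \(\fu\) with \(P^\fu_{t_0,\omega_0} \in O\). Let \((b^\fu_\theta, a^\fu_\theta)(t,\omega)\) be the point of \(\Theta_\theta(t,\omega)\) nearest to \((\fu(t,\omega^t), a_0(t,\omega))\). By Berge's maximum theorem, it depends continuously on \((\theta,t,\omega)\). Let \(\cC^\fu_\theta \subset \cC_\theta\) be the correspondence associated with this single pair. By the first paragraph, it has nonempty values and is upper hemicontinuous in \((\theta,t,\omega)\). For \(\theta = 0\) the pair equals \((b^\fu, a_0)\), and so
\[
\cC^\fu_0(t_0,\omega_0) = \big\{ P^\fu_{t_0,\omega_0} \big\} \subset O.
\]
Hence \(\cC^\fu_\theta(t,\omega) \subset O\) for all \((\theta,t,\omega)\) near \((0,t_0,\omega_0)\). In particular, \(\cC_\theta(t,\omega)\) meets \(O\) there. This is lower hemicontinuity at \((0,t_0,\omega_0)\).

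Finally, \(P \mapsto E^P[\psi]\) is continuous. Applying upper and lower hemicontinuity to its strict sublevel and superlevel sets shows that \(v_\theta(t,\omega)\) is continuous at \((0,t_0,\omega_0)\). \qed

\subsection{Proof of Theorem \ref{theo: continuity}}

Theorem \ref{theo: stability}, applied to coefficients that do not depend on \(\theta\), shows that \(\cC\) is continuous. The statement about \(v\) follows from Proposition \ref{prop: CN}. \qed

\end{document}
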